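\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}
\newtheorem{propo}{Proposition}
\newtheorem{obs}{Remark}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\uu}{\mathbf{u}}

\title[Asymptotic stability is not finitely determined]{Flat foci and the failure of finite determinacy for asymptotically stable equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether the asymptotic stability of an equilibrium of an analytic vector field is decided by a finite part of its Taylor series. We show that this fails already in the plane. There are stable analytic foci whose return map differs from the identity by less than the reciprocal of any prescribed iterated exponential, and perturbations of arbitrarily high order make them unstable. In dimension three, we give an explicit globally asymptotically stable polynomial vector field of degree seven with the same sensitivity. We also exhibit planar polynomial vector fields whose solutions approach an asymptotically stable equilibrium no faster than the reciprocal of any prescribed iterated logarithm.
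\end{abstract}

\maketitle

\section{Introduction}

Since the work of Lyapunov \cite{Lya}, the stability of a degenerate equilibrium has been studied by examining successive terms of the Taylor series of the vector field. Consider an analytic system with one zero eigenvalue, or one pair of imaginary eigenvalues, and all other eigenvalues in the left half-plane. Lyapunov showed that either finitely many terms settle the question, or there is a family of equilibria or of periodic orbits, in which case the stability is not asymptotic. Thus, in these critical cases, asymptotic stability is always detected after finitely many steps.

More precisely, let the origin be an asymptotically stable equilibrium of an analytic vector field $X$ on $\R^n$. We say that its stability is \emph{finitely determined} if there is $N$ such that the origin is asymptotically stable for every analytic vector field with the same $N$-jet as $X$. The basic question is whether this always holds. A related question is whether solutions always converge \emph{algebraically}, that is, like $O(t^{-\alpha})$ for some $\alpha>0$.

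Both answers are positive when the homogeneous or weighted homogeneous leading part of $X$ is asymptotically stable (Massera \cite{Mas}, Rosier \cite{Ros}). In the plane, Dumortier \cite{Dum} proved that an algebraically isolated singularity with a characteristic orbit is topologically determined by a finite jet. This leads to the \emph{monodromic} singularities, around which the orbits turn and a return map is defined. For nondegenerate and nilpotent ones, a focus has a nonzero Lyapunov coefficient \cite{Lya,Mou}. When the resolution produces a polycycle with hyperbolic vertices, Il'yashenko \cite{Il84} proved that a return map infinitely tangent to the identity is the identity. He also showed that this conclusion fails for a polycycle with two saddle-nodes on an analytic surface (see \cite{Il85}). That example is the closest precedent for our work, but it is not a singular point. We know of no earlier example of this behavior at a singular point.

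Other negative results on the stability problem concern the position of the stable systems in the space of jets. The problem is algebraically unsolvable \cite{Arn,Il72} and analytically unsolvable \cite{Il76,Med}. Recently, it was shown to be algorithmically undecidable in high dimension \cite{Kor,SLL}. These results do not exhibit a low-dimensional stable system all of whose jets are inconclusive.

\subsection{Goal and main results}

This work answers both questions in the negative. Write $\exp_\ell$ and $\log_\ell$ for the $\ell$-th iterates of $\exp$ and $\log$.

\begin{main}\label{thm:A}
Asymptotic stability is not finitely determined.
\begin{enumerate}
\item[(a)] For every $\ell\geq1$ there is a germ of analytic vector field on $\R^2$ with an asymptotically stable focus whose return map $\Pi$ on a half-axis satisfies, for some $c>0$ and all small $\rho>0$,
\[
0<\rho-\Pi(\rho)\leq 1/\exp_\ell(c\rho^{-2}).
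\]
For every $N$, some analytic vector field with the same $N$-jet is unstable.
\item[(b)] There is a globally asymptotically stable polynomial vector field of degree $7$ on $\R^3$ such that, for every $N$, some polynomial vector field with the same $N$-jet is unstable.
\end{enumerate}
In both cases there is also an unstable $C^\infty$ vector field with the same Taylor series.
\end{main}

\begin{main}\label{thm:B}
For every $\ell\geq1$ there is a planar polynomial vector field with an asymptotically stable equilibrium at the origin such that every nonzero solution $\uu(t)$ starting near the origin satisfies $|\uu(t_n)|\geq 1/\log_\ell t_n$ along a sequence $t_n\to\infty$. This equilibrium has no continuous subanalytic Lyapunov function.
\end{main}

For $\ell=1$ the vector field in Theorem~\ref{thm:B} is
\[
\dot u=(1-uv)v^3-u^2v,\qquad \dot v=-2uv^2-u^5 .
\]
Stable polynomial systems without a local polynomial Lyapunov function were found by Ahmadi and El Khadir \cite{AE}. Theorem~\ref{thm:B} also excludes all continuous semialgebraic ones.

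Table~\ref{tab} summarizes the situation. The case $n=1$ is elementary, and the examples extend to higher dimensions by adding stable linear equations. Hence the dimension in Theorems~\ref{thm:A}(a) and~\ref{thm:B} is optimal. We do not decide whether the focus in Theorem~\ref{thm:A}(a) can be taken polynomial.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
 & $n=1$ & $n=2$ & $n\geq3$\\
\hline
finite determinacy, analytic fields & yes & no & no\\
finite determinacy, polynomial fields & yes & open & no\\
algebraic convergence, polynomial fields & yes & no & no\\
\hline
\end{tabular}
\smallskip
\caption{Properties shared by all asymptotically stable equilibria in $\R^n$.}\label{tab}
\end{table}

The planar examples come from one family of monodromic singularities. During each turn, their orbits dive extremely close to the origin and then come back. We make such a center lose a little energy at the bottom of the dive and nowhere else. To do this analytically, we glue local models along the exceptional divisor and blow down. This technique is due to Lins Neto \cite{LN}; see \cite{BCL} for the real center problem. The three-dimensional example uses delayed loss of stability and its sensitivity to small forcing \cite{Ben}.

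\subsection{Structure of the paper}

Section~\ref{sec:pre} collects the tools on blowing down and on rotated vector fields. Section~\ref{sec:fam} analyzes the family of monodromic singularities. Section~\ref{sec:ex} contains the examples. Theorem~\ref{thm:B} follows from Theorem~\ref{teo:slow}, and Theorem~\ref{thm:A} follows from Theorems~\ref{teo:flat} and~\ref{teo:3d}.

\section{Preliminary results}\label{sec:pre}

\subsection{Blowing down real foliations}

We use two classical results.

\begin{teo}[{\cite[Theorem III.4.1]{BHPV}}]\label{teo:cast}
A smooth rational curve of self-intersection $-1$ in a smooth complex surface is the exceptional curve of the blow-up of a point of a smooth complex surface.
\end{teo}

\begin{teo}[{\cite[\S2]{IY}}]\label{teo:ext}
A nonsingular holomorphic foliation by curves of a punctured neighborhood of $0\in\C^2$ is generated, near $0$, by a holomorphic vector field that has no zeros outside $0$.
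\end{teo}

\begin{propo}\label{prop:down}
Let $S$ be a smooth complex surface with an antiholomorphic involution $\tau$. Let $E=E_1\cup\dots\cup E_k$ be a chain of $\tau$-invariant smooth rational curves, meeting transversally, with self-intersections $-2,\dots,-2,-1$. Let $\mathcal G$ be a $\tau$-invariant nonsingular holomorphic foliation of $S\setminus E$. Then a neighborhood of $E$ is obtained from a neighborhood of $0\in\C^2$ by $k$ blow-ups, the first of which creates $E_1$. In suitable coordinates, $\tau$ is complex conjugation and $\mathcal G$ is generated by a real analytic vector field with no zeros outside $0$.
\end{propo}

\begin{proof}
Contract $E_k,\dots,E_1$ in this order by Theorem~\ref{teo:cast}. Each contraction raises the self-intersection of the next curve to $-1$. The involution descends, by Riemann's extension theorem. Take coordinates $\zeta$ in which its linear part is conjugation. In the coordinates $(\zeta+\overline{\zeta\circ\tau})/2$ it is exactly conjugation.

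Let $Y$ be the generator given by Theorem~\ref{teo:ext}. The field $Y^*(\zeta)=\overline{Y(\bar\zeta)}$ generates the same foliation, so $Y^*=aY$ for a holomorphic function $a$, by Hartogs' theorem. Choose $\lambda\in\C$ with $\lambda+\bar\lambda a(0)\neq0$. Then $\lambda Y+\bar\lambda Y^*$ is a real generator.
\end{proof}

\subsection{Rotated vector fields}

For $X=(P,Q)$ put $X^\perp=(-Q,P)$, and write $\uu=(u,v)$. The next result is a quantitative form of the comparison principle for rotated fields \cite{Duff}.

\begin{propo}\label{prop:rot}
Let $X$ be analytic, with a monodromic singularity at the origin around which the orbits turn clockwise. Let $\Pi$ be the return map of the positive $v$-axis. Assume that, in the chart $u=\eta v$, the lifted foliation is regular at $\eta=v=0$ and has $\{v=0\}$ as a leaf. Let $\psi(r)$ be $r^{2N}$, with $N\geq1$, or $e^{-1/r}$. If
\[
|\rho-\Pi(\rho)|=o\big(\rho\,\psi(\rho/2)\big),
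\]
then the origin is unstable for $X_\psi=X+\psi(|\uu|)X^\perp$.
\end{propo}

\begin{proof}
Near $\eta=v=0$ there is an analytic first integral $\varrho=v\phi(\eta,v)$ with $\phi(0,v)=1$. Its gradient in the variables $(u,v)$ is $(\phi_\eta,\ \phi+v\phi_v-\eta\phi_\eta)$. In a sufficiently thin and short cone $\{-\eta_0v\leq u\leq0,\ 0<v<v_0\}$, this gradient is close to a constant vector $(a,1)$. There $X^\perp$ is a positive multiple of $\nabla\varrho$, and the direction of $X_\psi$ is close to that of $(1,-a)$.

Follow the orbit of $X$ from $(0,\rho)$ until it reaches the left edge of the cone, where $\varrho=\Pi(\rho)$. From there, follow $X_\psi$ to a point $(0,\rho')$. This second arc has length at least $c\rho$ and lies in $\{|\uu|\geq\rho/2\}$. Along it, $\varrho$ grows at the rate $\psi|\nabla\varrho|/\sqrt{1+\psi^2}\geq\psi(\rho/2)/4$ per unit length. Hence, for small $\rho$,
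\[
\rho'\geq\Pi(\rho)+c\rho\,\psi(\rho/2)/4>\rho .
\]
The two arcs and the segment from $(0,\rho)$ to $(0,\rho')$ bound a closed disc $\Omega_\rho$ around the origin. The field $X_\psi$ points out of $\Omega_\rho$ along the first arc and along the segment, and it is tangent to the second arc. So the complement of $\Omega_\rho$ is positively invariant. These discs shrink to the origin as $\rho\to0$.

Suppose that the origin is stable for $X_\psi$. A nonzero orbit starting near the origin stays in a small disc and outside some $\Omega_\rho$. The fields $X_\psi$ and $X$ have the same zeros. By the Poincar\'e--Bendixson theorem, $X_\psi$ has a small periodic orbit around the origin. This orbit contains a point $(0,\rho_1)$ with $\rho_1>0$. But at that point it leaves $\Omega_{\rho_1}$ and cannot return, a contradiction.
\end{proof}

\section{Analysis of a family of monodromic singular points}\label{sec:fam}

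Fix $k\geq2$. For $\sigma\in\{-1,0,1\}$, let $X_\sigma$ be the polynomial vector field
\begin{equation}\label{eq:fam}
\begin{aligned}
\dot u&=(1+\sigma uv)v^{2k-1}-\sum_{i=1}^{k-1}u^{i(i+1)}v^{2(k-i)-1},\\
\dot v&=-\sum_{i=1}^{k-1}(i+1)u^{i(i+1)-1}v^{2(k-i)}-u^{k(k+1)-1}.
\end{aligned}
\end{equation}
Since $\dot v$ has the sign of $-u$, the origin is its only real zero. The field is odd. The change $(u,v,t)\mapsto(u,-v,-t)$ takes $X_\sigma$ to $X_{-\sigma}$. It therefore suffices to study the first quadrant.

Put $\gamma=1+\sigma uv$ and $m_i=u^{i(i+1)}v^{2(k-i)}$ for $0\leq i\leq k$. In the open first quadrant,
\begin{equation}\label{eq:log}
\frac{d}{dt}(\log u^2,\log v^2)=\frac{2}{uv}\sum_{i=0}^k m_ie_i,
\end{equation}
where $e_0=(\gamma,0)$, $e_i=(-1,-i-1)$ for $0<i<k$, and $e_k=(0,-1)$.

We also need two blow-up charts. In the chart $u=\eta v$ one has $m_i=\eta^{i(i+1)}v^{2k+i(i-1)}$, and
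\begin{equation}\label{eq:top}
\dot\eta=v^{2k-2}\big(1+\eta^2+O(v^2)\big),\qquad \dot v=O(v^{2k-1}).
\end{equation}
In the chart $v=wu^k$ one has $m_i=w^{2(k-i)}u^{k(k+1)+(k-i)(k-i-1)}$, and
\begin{equation}\label{eq:bottom}
\dot w=-u^{k^2-1}\big(1+O(u^2)\big),\qquad \dot u=O(u^{k^2}).
\end{equation}
After division by $v^{2k-2}$ and $u^{k^2-1}$, respectively, these fields are regular and tangent to the divisor. For \eqref{eq:top} this holds at every real $\eta$, and for \eqref{eq:bottom} at every complex $w$.

\begin{propo}\label{prop:pass}
There are $c,K>0$ with the following property. For small $\rho>0$, the orbit of $X_\sigma$ from $(0,\rho)$ crosses the first quadrant inside $[0,2\rho]\times[0,\rho]$ and reaches a point $(D_\sigma(\rho),0)$. Moreover:
\begin{enumerate}
\item[(i)] $0<D_\sigma(\rho)\leq1/\exp_{k-1}(c\rho^{-2})$;
\item[(ii)] $D_0'(\rho)\geq D_0(\rho)^K$;
\item[(iii)] $D_{-1}(\rho)<D_1(\rho)$.
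\end{enumerate}
\end{propo}

\begin{proof}
In the open quadrant $v$ decreases. Near the origin, $\dot u<0$ for $u\geq2v$, because there $m_1\geq4m_0>\gamma m_0$. This gives the stated rectangle.

By \eqref{eq:top}, the orbit reaches the line $v=u$ at a point with $u=u_1$, and $\rho\mapsto u_1$ is a germ of analytic diffeomorphism at $0$. Suppose that it has reached the curve $v=u^j$, with $j<k$, at a point with $u=u_j$. In the sector $u^{j+1}\leq v\leq u^j$ use the variables
\[
x=\frac{m_{j+1}}{m_j}=\frac{u^{2j+2}}{v^2}\leq1,\qquad y=\frac{m_{j-1}}{m_j}=\frac{v^2}{u^{2j}}\leq1 .
\]
Then $xy=u^2$, and $m_i/m_j\leq u^2\leq y$ whenever $|i-j|\geq2$. Introduce the time $ds=2m_j\,dt/(uv)$.

By \eqref{eq:log}, the term $i=j$ contributes $-1$ to $d\log y/ds$. The terms $i=j\pm1$ contribute nonpositive amounts, and the others contribute $O(u^2)$. To $d\log x/ds$, the term $i=j$ contributes $0$, the term $i=j+1$ contributes $x$, and the others contribute $O(y)$. Thus
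\begin{equation}\label{eq:sn}
\frac{d\log y}{ds}\leq-\frac12,\qquad \frac{d\log x}{ds}=x+O(y),
\end{equation}
and both derivatives are bounded.

The orbit enters the sector at $s=0$ with $y=1$ and $x=u_j^2$. While it stays there, $y\leq e^{-s/2}$. So the integral $I(s)$ of the term $O(y)$ is bounded, uniformly in $\rho$. By \eqref{eq:sn},
\[
\frac{d}{ds}\left(\frac{e^{I}}{x}\right)=-e^{I}.
\]
Therefore $x$ reaches $1$ at a finite time $s\geq c_1u_j^{-2}$. At that moment $v=u^{j+1}$ and $u^2=y$, so
\begin{equation}\label{eq:dive}
0<u_{j+1}^2\leq\exp(-c_1u_j^{-2}/2).
\end{equation}
After $k-1$ such steps the orbit reaches $w=1$. By \eqref{eq:bottom}, it then reaches $w=0$, and $u_k\mapsto D_\sigma$ is a germ of analytic diffeomorphism at $0$. Iterating \eqref{eq:dive} gives (i).

To prove (ii), take $\sigma=0$ and consider $Z=\sum m_ie_i/\sum m_i$ in the coordinates $(\log u^2,\log v^2)$. This field is bounded and has bounded derivatives. For $v\leq u$ we have $m_0\leq m_1$, so its second component is at most $-1/2$. The passage from $v=u$ to $v=u^k$ therefore takes time at most $4k\log(1/u_k)$.

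These two curves are straight lines in the present coordinates. By \eqref{eq:sn}, the normal component of $Z$ on the first line is bounded away from zero. By Liouville's formula, the derivative of the transition map is the ratio of the normal components times $\exp\int\operatorname{div}Z$, up to a constant factor. Hence
\[
\frac{d\log u_k}{d\log u_1}\geq c_2u_k^{K_1}
\]
for some constants $c_2,K_1>0$. Composing with the two analytic germs above gives (ii).

Finally, $X_1-X_{-1}=2uv^{2k}\partial_u$, and $\dot v<0$ for both fields. Label each point of the quadrant near the origin by the height at which its backward $X_{-1}$-orbit meets the $v$-axis. This label increases strictly along the orbits of $X_1$. Thus $D_{-1}^{-1}(D_1(\rho))>\rho$, which is (iii).
\end{proof}

Each $D_\sigma$ is continuous and increasing, and it tends to $0$ with $\rho$. By the symmetries, the origin is monodromic for $X_\sigma$, and half a turn takes $(0,\rho)$ to
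\begin{equation}\label{eq:half}
\big(0,\,-D_{-\sigma}^{-1}(D_\sigma(\rho))\big).
\end{equation}
In particular, $X_0$ has a center. Its orbit through $(0,\rho)$ meets the $u$-axis at $\pm D_0(\rho)$.

\section{The counterexamples}\label{sec:ex}

\subsection{Planar polynomial systems}

\begin{teo}\label{teo:slow}
Consider system \eqref{eq:fam} with $\sigma=-1$ and $k=\ell+1$. The origin is asymptotically stable and has the properties stated in Theorem~\ref{thm:B}.
\end{teo}

\begin{proof}
By \eqref{eq:half} and Proposition~\ref{prop:pass}(iii), each half-turn strictly decreases the distance to the origin along the $v$-axis. The arc between two such crossings stays within three times the initial distance. So the origin is asymptotically stable.

Let $t_n\to\infty$ be the times at which a solution crosses the $v$-axis, and put $\rho_n=|\uu(t_n)|$. In the quarter-turn before $t_n$, the solution was at distance $D_1(\rho_n)$ from the origin. Since $X_{-1}=O(|\uu|^3)$, the derivative of $1/|\uu(t)|$ is at most $1$ in absolute value near the origin. For large $n$, Proposition~\ref{prop:pass}(i) gives
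\[
t_n\geq\frac1{D_1(\rho_n)}-\frac1{\rho_n}\geq\exp_\ell(1/\rho_n),
\]
that is, $\rho_n\geq1/\log_\ell t_n$.

Suppose that $V$ is continuous, subanalytic, positive definite and nonincreasing along orbits near the origin. The \L ojasiewicz inequality gives $|\uu|^a\leq V(\uu)\leq|\uu|^b$ near the origin, for some $a,b>0$. Then $\rho_n^a\leq D_1(\rho_n)^b$, contrary to Proposition~\ref{prop:pass}(i).
\end{proof}

\subsection{Planar analytic systems}

We now modify the center $X_0$ at the deepest part of its orbits.

\begin{teo}\label{teo:flat}
For each $k\geq2$ there is a germ of planar analytic vector field $X$ with an asymptotically stable focus at the origin whose return map on the positive $v$-axis satisfies
\[
0<\rho-\Pi(\rho)\leq D_0(\rho)\leq1/\exp_{k-1}(c\rho^{-2}).
\]
The origin is unstable for $X+|\uu|^{2N}X^\perp$, for every $N\geq1$, and for $X+e^{-1/|\uu|}X^\perp$.
\end{teo}

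\begin{proof}
\emph{Step 1: the surgery.} Blow up $\C^2$ at the origin, and then $k-1$ more times at the point where the strict transform of the $u$-axis meets the last exceptional curve. The resulting surface $\tilde S$ contains a chain $E=E_1\cup\dots\cup E_k$ with self-intersections $-2,\dots,-2,-1$. The function $w=v/u^k$ extends to a holomorphic map $\tilde S\to\C\mathbb P^1$. It is a coordinate on $E_k$, and it equals $\infty$ on the other curves of the chain. In the chart $(u,w)$ we have $E_k=\{u=0\}$.

Let $\mathcal F$ be the foliation of $\tilde S$, with isolated singularities, defined by $X_0$. By \eqref{eq:bottom}, near the disc $\{u=0,\ |w|\leq4\}$ it has a real holomorphic first integral $H$ with $H(u,0)=u$. The pair $(w,H)$ is a system of coordinates there.

Fix an integer $p\geq K+2$ with $p\equiv k\pmod 2$. For small $\delta>0$, give the bidisc $B=\{|w|<3,\ |h|<\delta\}$ the foliation
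\begin{equation}\label{eq:patch}
(1+w^2)\,dh-h^p\,dw=0 .
\end{equation}
Its only singular points are $(w,h)=(\pm i,0)$. The function $\arctan(1/w)$ is holomorphic for $|w|>1$. On $A=B\cap\{|w|>2\}$, define an embedding $\Gamma:A\to\tilde S$ by $(w,h)\mapsto(w,H)$, where
\[
H=h\big(1-(p-1)h^{p-1}\arctan(1/w)\big)^{-1/(p-1)} .
\]
Then
\begin{equation}\label{eq:glue}
H^{1-p}=h^{1-p}-(p-1)\arctan(1/w),
\end{equation}
and the right-hand side is constant on the leaves of \eqref{eq:patch}. So $\Gamma$ takes \eqref{eq:patch} to $\mathcal F$. It also commutes with conjugation.

Take a conjugation-invariant neighborhood of $E$ so thin that its part over $2<|w|<3$ lies in $\Gamma(A)$, and that it contains no singular point of $\mathcal F$ outside $E$. Let $S'$ be the union of $\Gamma(A)$ with the part of this neighborhood where $|w|>2$. Glue $B$ to $S'$ by $\Gamma$, and call the result $S$. The map $w$ is defined on $S$ and separates $B\setminus A$ from $S'\setminus\Gamma(A)$, so $S$ is Hausdorff. It is thus a complex surface with an antiholomorphic involution and an invariant foliation. It contains a copy of $E$. Since $\partial H/\partial h=1$ along $h=0$, the normal bundle of $E_k$ is unchanged, and so are all the self-intersections.

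By Proposition~\ref{prop:down}, the new foliation comes from a germ $X$ of real analytic vector field with no zeros outside the origin. The strict transform of the old $v$-axis lies in $S'$ and meets $E_1$ transversally, away from $E_2$. It therefore descends to a smooth real analytic curve on which $v$ is a coordinate. We choose the new coordinates so that this curve is again the $v$-axis, with the same parameter.

\emph{Step 2: the return map.} In $S'$ the real leaves are arcs of the closed orbits of $X_0$. We choose the sign of $X$ so that it orients them as $X_0$ does. Reversing the new coordinate $u$ if necessary, the motion is clockwise. In $B$ the real leaves near $h=0$ are graphs over $-3<w<3$, along which $h^{1-p}+(p-1)\arctan w$ is constant. For real $w\neq0$,
\[
\arctan w+\arctan(1/w)=\tfrac\pi2\operatorname{sgn}w .
\]
By \eqref{eq:glue}, $H^{1-p}$ increases by $(p-1)\pi$ when a leaf crosses $B$ with $w$ decreasing. It decreases by the same amount when the leaf crosses with $w$ increasing.

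A leaf crosses $B$ twice in each turn, where the orbits of $X_0$ crossed the $u$-axis. At the first crossing, $H>0$ and $w$ decreases. At the second, $H<0$, and \eqref{eq:bottom} shows that $w$ decreases if $k$ is odd and increases if $k$ is even. Since $p\equiv k\pmod2$, each of the two crossings increases $|H|^{1-p}$ by $(p-1)\pi$. On the orbit of $X_0$ through $(0,\rho)$ we have $|H|=D_0(\rho)$ near both crossings. Consequently,
\begin{equation}\label{eq:return}
D_0(\Pi(\rho))^{1-p}=D_0(\rho)^{1-p}+2\pi(p-1).
\end{equation}
Hence $\Pi(\rho)<\rho$. Every real point of $S\setminus E$ near $E$ lies on one of these leaves, and the arc of one turn tends to $E$ as $\rho\to0$. So the origin is an asymptotically stable focus of $X$.

Put $d=D_0(\rho)$. By \eqref{eq:return}, $d-D_0(\Pi(\rho))\leq2\pi d^p$. In particular, $D_0\geq d/2$ on $[\Pi(\rho),\rho]$ for small $\rho$. Proposition~\ref{prop:pass}(ii) now gives
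\[
\rho-\Pi(\rho)\leq\frac{2\pi d^p}{(d/2)^K}\leq d .
\]

\emph{Step 3: instability.} The foliation has not been changed near $E_1$. By \eqref{eq:top}, it is regular at the point where the $v$-axis meets $E_1$, and $E_1$ is a leaf there. Moreover, $\rho-\Pi(\rho)\leq e^{-c/\rho^2}$. So Proposition~\ref{prop:rot} applies with $\psi(r)=r^{2N}$ and with $\psi(r)=e^{-1/r}$.
\end{proof}

\begin{obs}
The Dulac series of $\Pi$ is the identity, although the origin is not a center. The choice of transversal matters here. On the curve $w=5/2$, $H>0$, which meets the deepest component $E_k$, the return map is $H\mapsto H-2\pi H^p+\cdots$.
\end{obs}

\subsection{Polynomial systems in dimension three}

\begin{teo}\label{teo:3d}
Put $R=x^2+y^2$ and consider the system
\begin{equation}\label{eq:3d}
\begin{aligned}
\dot x&=-R^2y+\tfrac1{12}R(z^2-6R^2)\,x,\\
\dot y&=R^2x+\tfrac1{12}R(z^2-6R^2)\,y,\\
\dot z&=z(x^2-y^2-z^2)+\psi(R).
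\end{aligned}
\end{equation}
For $\psi=0$, the origin is globally asymptotically stable. It is unstable for $\psi(R)=R^N$, for every $N\geq1$, and for $\psi(R)=e^{-1/\sqrt R}$.
\end{teo}

\begin{proof}
The $z$-axis is invariant, and on it $\dot z=-z^3$. Off this axis, let $\theta$ be the polar angle of $(x,y)$ and put $s=1/R$. The system becomes
\begin{equation}\label{eq:cyl}
\dot s=R^2-\tfrac16z^2,\qquad \dot\theta=R^2,\qquad \dot z=z(R\cos2\theta-z^2)+\psi(R).
\end{equation}

\emph{The unperturbed system.} Let $\psi=0$. The sets $\{R\leq C,\ z^2\leq C\}$ with $C\geq1$ are positively invariant, so all forward solutions are bounded. Define
\[
W=z^2e^{s(2-\sin2\theta)},\qquad L=s-\tfrac16\log(1+W).
\]
When $W$ is differentiated, the two terms containing $\cos2\theta$ cancel, and
\[
\dot W=W\big(-2z^2+(2-\sin2\theta)(R^2-\tfrac16z^2)\big)\leq W(3R^2-2z^2).
\]
With $q=W/(1+W)$, it follows that
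\[
\dot L\geq\tfrac12R^2+\tfrac16(2q-1)z^2 .
\]
If $W\geq1$, the last term is nonnegative. If $W<1$, then $z^2<e^{-s}\leq s^{-2}=R^2$. In either case,
\begin{equation}\label{eq:L}
\dot L\geq\tfrac13R^2 .
\end{equation}
Since $1+W\leq(1+z^2)e^{3s}$, we also have
\begin{equation}\label{eq:Ls}
\tfrac12s-\tfrac16\log(1+z^2)\leq L\leq s .
\end{equation}

For initial data near the origin, \eqref{eq:L} and \eqref{eq:Ls} give $s(t)\geq s(0)/2-1$. Also, $z^2$ decreases whenever $z^2>R$. This proves stability. If $L$ were bounded along a forward solution, then $s$ would be bounded by \eqref{eq:Ls}, and \eqref{eq:L} would make $L$ grow at least linearly. Hence $L\to\infty$, and so $R\to0$. The inequality $\frac{d}{dt}z^2\leq2z^2(R-z^2)$ then gives $z\to0$.

\emph{The perturbed systems.} Each of the given functions $\psi$ is positive and increasing for $R>0$, and $R\log\psi(R)\to0$ as $R\to0$. Fix a small $\delta>0$. Suppose that a solution with $R(0)>0$ and $z(0)\geq0$ remains in $\{R\leq\delta,\ |z|\leq1\}$ for all $t\geq0$. Then $z\geq0$ for all $t\geq0$. Since $ds/d\theta\leq1$ and $\dot\theta=s^{-2}$, we have $\theta\to\infty$.

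Consider the arcs $J_n=\{|\theta-n\pi|\leq\pi/6\}$, on which $\cos2\theta\geq1/2$. Let $s_n\geq1/\delta$ be the value of $s$ at the beginning of $J_n$. We claim that $s\leq s_n-5$ somewhere on $J_n$.

Otherwise, $s_n-5<s\leq s_n+2$ on $J_n$. Put $\kappa=\psi(1/(s_n+2))$, so that $\kappa\leq\psi(R)\leq1$ there. By \eqref{eq:cyl},
\[
\frac{d}{dt}\log(z+\kappa)\geq\frac{z(R/2-z^2)+\kappa}{z+\kappa}\geq\frac R2-z^2 .
\]
We integrate over $J_n$, using $R\,dt=s\,d\theta$ and $\log(1/\kappa)=o(s_n)$. For $\delta$ small enough,
\[
\int_{J_n}z^2\,dt\geq\frac{s_n-5}{2}-\log\frac2\kappa\geq\frac{s_n}3 .
\]
At the end of $J_n$ we then have $s\leq s_n+\pi/3-s_n/18<s_n-5$. This contradiction proves the claim.

Since $ds/d\theta\leq1$, the claim gives $s_{n+1}\leq s_n-5+\pi<s_n-1$ for all large $n$. This is impossible, because $s>0$. Hence every solution with $R(0)>0$ and $z(0)\geq0$ leaves the fixed neighborhood $\{R\leq\delta,\ |z|\leq1\}$, and the origin is unstable.
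\end{proof}

\begin{thebibliography}{99}

\bibitem{AE} A.~A. Ahmadi and B. El Khadir, \emph{A globally asymptotically stable polynomial vector field with rational coefficients and no local polynomial Lyapunov function}, Systems Control Lett., 121 (2018), pp.~50--53.

\bibitem{Arn} V.~I. Arnol'd, \emph{Algebraic unsolvability of the problem of Lyapunov stability and the problem of topological classification of singular points of an analytic system of differential equations}, Funct. Anal. Appl., 4 (1970), pp.~173--180.

\bibitem{BHPV} W. Barth, K. Hulek, C. Peters, and A. Van de Ven, \emph{Compact Complex Surfaces}, 2nd ed., Springer, 2004.

\bibitem{Ben} E. Beno\^it, ed., \emph{Dynamic Bifurcations}, Lecture Notes in Math. 1493, Springer, 1991.

\bibitem{BCL} M. Berthier, D. Cerveau, and A. Lins Neto, \emph{Sur les feuilletages analytiques r\'eels et le probl\`eme du centre}, J. Differential Equations, 131 (1996), pp.~244--266.

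\bibitem{Duff} G.~F.~D. Duff, \emph{Limit-cycles and rotated vector fields}, Ann. of Math., 57 (1953), pp.~15--31.

\bibitem{Dum} F. Dumortier, \emph{Singularities of vector fields on the plane}, J. Differential Equations, 23 (1977), pp.~53--106.

\bibitem{Il72} Yu.~S. Il'yashenko, \emph{Algebraic nonsolvability and almost algebraic solvability of the center--focus problem}, Funct. Anal. Appl., 6 (1972), pp.~197--202.

\bibitem{Il76} Yu.~S. Il'yashenko, \emph{Analytic unsolvability of the stability problem and the problem of topological classification of the singular points of analytic systems of differential equations}, Math. USSR-Sb., 28 (1976), pp.~140--152.

\bibitem{Il84} Yu.~S. Il'yashenko, \emph{Limit cycles of polynomial vector fields with nondegenerate singular points on the real plane}, Funct. Anal. Appl., 18 (1984), pp.~199--209.

\bibitem{Il85} Yu.~S. Il'yashenko, \emph{Dulac's memoir ``On limit cycles'' and related problems of the local theory of differential equations}, Russian Math. Surveys, 40:6 (1985), pp.~1--49.

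\bibitem{IY} Yu. Ilyashenko and S. Yakovenko, \emph{Lectures on Analytic Differential Equations}, Grad. Stud. Math. 86, Amer. Math. Soc., 2008.

\bibitem{Kor} M. Korda, \emph{Lyapunov stability of polynomial vector fields is undecidable}, arXiv:2609.22058, 2026.

\bibitem{LN} A. Lins Neto, \emph{Construction of singular holomorphic vector fields and foliations in dimension two}, J. Differential Geom., 26 (1987), pp.~1--31.

\bibitem{Lya} A.~M. Lyapunov, \emph{The General Problem of the Stability of Motion}, Kharkov, 1892; English translation, Taylor \& Francis, 1992.

\bibitem{Mas} J.~L. Massera, \emph{Contributions to stability theory}, Ann. of Math., 64 (1956), pp.~182--206.

\bibitem{Med} N.~B. Medvedeva, \emph{On analytic insolubility of the stability problem on the plane}, Russian Math. Surveys, 68 (2013), pp.~923--949.

\bibitem{Mou} R. Moussu, \emph{Sym\'etrie et forme normale des centres et foyers d\'eg\'en\'er\'es}, Ergodic Theory Dynam. Systems, 2 (1982), pp.~241--251.

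\bibitem{Ros} L. Rosier, \emph{Homogeneous Lyapunov function for homogeneous continuous vector field}, Systems Control Lett., 19 (1992), pp.~467--473.

\bibitem{SLL} I.~O. Shevchenko, J. Liu, and X. Liu, \emph{Global asymptotic stability of homogeneous polynomial vector fields is undecidable}, arXiv:2610.12434, 2026.

\end{thebibliography}
\end{document}
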